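# The topology of Lorentzian length spaces with timelike curvature bounded below

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the local topology of finite-dimensional, globally hyperbolic, regular Lorentzian length spaces with timelike curvature bounded below. Every point has a neighborhood homeomorphic to the product of a timelike interval with the cone over a positively curved Alexandrov space. It follows that Geroch's splitting theorem holds in this setting, and that in dimension four the space is a topological manifold with boundary outside a locally finite family of world lines. We also show that the topology of spatially compact spaces is stable under non-collapsed convergence. These are Lorentzian counterparts of Perelman's conical neighborhood and stability theorems.

## 1 Introduction

A lower curvature bound in the sense of triangle comparison has strong topological consequences in metric geometry. Building on [BGP92], Perelman showed that every point of a finite-dimensional Alexandrov space has a neighborhood homeomorphic to its tangent cone, and that the topology of compact Alexandrov spaces is stable under non-collapsed convergence [Per91, Per93, Kap07].

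Kunzinger and Sämann [KS18] carried triangle comparison over to Lorentzian signature, with the time separation function $\tau$ in place of the metric. Their spaces need not be manifolds. The aim of the present work is to find out how much of the topological structure of spacetime is restored by a curvature bound.

We call $X$ an *Alexandrov spacetime* if it is a connected, globally hyperbolic, regular Lorentzian length space of finite covering dimension with timelike curvature bounded below [KS18, Defs. 3.22 and 4.7]. For such a space of dimension $n$ we prove the following.

- Every point has a neighborhood homeomorphic to $\mathbb R\times C(\Sigma)$, where $\Sigma$ is a compact $(n-2)$-dimensional Alexandrov space of curvature $\ge1$ and the $\mathbb R$-lines are timelike (Theorem 6.1). Every such $\Sigma$ occurs.
- $X$ is homeomorphic to a product $\mathbb R\times S$ whose lines are inextendible timelike curves, and every Cauchy set is homeomorphic to $S$ (Theorem 6.2).
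- For $n\le 3$, $X$ is a topological manifold with boundary. For $n=4$ the only other singularities are isolated world lines of cones over $\mathbb{RP}^2$ (Corollary 6.3).
- If $n$-dimensional Alexandrov spacetimes converge to $X$ with a uniform curvature bound, and $X$ has a compact Cauchy set, then they are eventually homeomorphic to $X$ (Theorem 6.4).

No manifold structure, reference measure or extendibility of geodesics is assumed.

For smooth spacetimes the second statement is Geroch's theorem [Ger70]. Burtscher and García-Heveling [BGH21] showed that it fails for globally hyperbolic Lorentzian length spaces, whose Cauchy sets need not even be homotopy equivalent. Under lower curvature bounds it was known in rigid situations, namely in the presence of a timelike line [BORS23] or of a geodesic of maximal length [Ber24]. Further work on such bounds includes their equivalent formulations [BKR24], globalization [BHNR23], and an almost splitting theorem for smooth spacetimes [GGM+26]. We know of no earlier description of the topology near an arbitrary point.

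Perelman's arguments use geodesics between arbitrary pairs of points, whereas here there are no spacelike geodesics. We proceed in two stages. Near a point which almost lies on a timelike geodesic, we run a reverse induction modelled on [Per91, Per93], with timelike gradient curves in place of the maxima of concave functions. The averaging and counting argument in this induction goes back to Perelman and to Yamaguchi's rescaling method [Yam12].

The remaining points, such as those on spacelike conical singularities, have no approximate product structure at any scale. To reach them we show that the gradient semiflow of $\tau(a,\cdot)$ can be approximated by flows of homeomorphisms. We then use an argument inspired by M. Brown's theorem on inverse limits [Bro60].

The paper is organized as follows. Section 2 contains the basic estimates, gradient curves and a gluing lemma for flows. In Section 3 we study blow-ups and dimension. Sections 4 and 5 carry out the two stages just described, and Section 6 derives the main theorems.

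We end this introduction by fixing conventions. In an Alexandrov spacetime $\tau$ is finite and continuous, chronological diamonds form a basis of the topology, and points $p\ll q$ are joined by a maximal timelike curve [KS18, Thms. 3.18, 3.26, 3.28, 3.30]. A *geodesic* is such a curve, future or past directed, parametrized by $\tau$-length. Our timelike curves are only required to be continuous. By non-total imprisonment they are locally rectifiable, so up to parametrization they are timelike curves in the sense of [KS18].

We write $\tau_p=\tau(p,\cdot)$ and $\tau^q=\tau(\cdot,q)$. For $y\ll z$ we set $\Delta u=u(z)-u(y)$, and $\partial_\gamma u$ is the right derivative of $u\circ\gamma$ at $0$. The open cone over $L$ is $C(L)$, and $C(\emptyset)$ is a point. Time duals of statements are used freely. For standard Alexandrov geometry we refer to [BGP92, Pet07, AKP24].

## 2 Basics

### 2.1 Families and comparison

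It is convenient to treat varying spaces from the start.

**Definition 2.1.** A *family* is a continuous map $\pi:\mathcal X\to P$ of locally compact separable metrizable spaces, whose fibers are Alexandrov spacetimes, such that:

1. Every point lies on a continuous local section.
2. $\tau$ is continuous on the set of pairs lying in a common fiber.
3. The union of all diamonds with tips in a given compact set is relatively compact.
4. Every point has a neighborhood which meets the fibers in comparison neighborhoods, with bounded curvature constants $K$.

We say that $X_l$ *converges* to $X_\infty$ if these spaces are the fibers of a family over $\bar{\mathbb N}=\mathbb N\cup\{\infty\}$.

A single space is a family over a point. If $\Pi\subseteq\mathbb R^j$ is open, then $\mathcal X\times\Pi$ is a family over $P\times\Pi$. Convergence holds, for example, if the spaces satisfy a common global curvature bound and converge in the pointed Gromov–Hausdorff sense for some proper metrics, with $\tau$ converging uniformly on bounded sets and diamonds with bounded tips staying bounded.

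All causal notions are understood fiberwise. Auxiliary points are extended to nearby fibers by local sections. Limit points of $I(p,q)$ from neighboring fibers lie in $I(p',q')$ whenever $p'\ll p$ and $q\ll q'$. Hence diamonds over small open subsets of $P$ form a basis of $\mathcal X$.

For the local theory, fix $a_0\ll b_0$ in a small causally convex comparison neighborhood, and a diamond $\Omega\Subset I(a_0,b_0)$. Constants $C$ may depend on these choices.

Let $\operatorname{sn}''=K\operatorname{sn}$ with $\operatorname{sn}0=0$ and $\operatorname{sn}'0=1$, and put $\operatorname{cn}=\operatorname{sn}'$ and $\operatorname{md}s=\int_0^s\operatorname{sn}$. For a geodesic $\gamma$ and a point $z$, let $\ell(s)$ be the time separation of $z$ and $\gamma(s)$, in whichever order it is positive.

Any two points of $\gamma$ with $\ell>0$ span a timelike triangle with $z$, and in the model space $\operatorname{md}\ell$ extends to a solution of $H''=1+KH$. So between any two points of the possibly disconnected set $\{\ell>0\}$, the function $\operatorname{md}\ell$ lies, on that set, below the solution with the same endpoint values (cf. [BKR24]). Thus $\operatorname{md}\ell$ is convex on each component. Moreover, if $\ell(0),\ell(s)>0$ and $\lambda$ is a one-sided derivative of $\ell$ at $0$, then
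$$\operatorname{md}\ell(s)\ \ge\ \operatorname{md}\ell(0)\operatorname{cn}s+\lambda\operatorname{sn}\ell(0)\operatorname{sn}s+\operatorname{md}s. \tag{2.1}$$

### 2.2 A local metric

**Lemma 2.2.** *Let $\gamma$ be a future directed geodesic with $y=\gamma(0)$ in its interior, let $\beta$ be a geodesic from $y$ to $b\gg y$, and suppose that $(\tau^b\circ\gamma)'(0)=-\lambda$ exists. If $\Delta u\ge c\tau$ with $c\in\{0,1\}$, then for $R\ge3$*
$$\partial_\gamma u\le R\lambda\big(\partial_\beta u-c\sqrt{1-2/R}\big),$$
*whenever these derivatives exist.*

**Proof:** The semiconvex function $\tau^{\beta(S)}\circ\gamma$ is touched from above at $0$ by $\tau^b\circ\gamma-\tau(\beta(S),b)$. So it also has derivative $-\lambda$. Put $S=R\lambda s$. By (2.1) and continuity, $\tau(\gamma(s),\beta(S))\ge S(\sqrt{1-2/R}-o(1))$ as $s\to0$. Now use $u(\gamma(s))\le u(\beta(S))-c\,\tau(\gamma(s),\beta(S))$. ∎

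Put $T=-\tau^{b_0}$ and let $d$ be its null distance [SV16] on the fibers of $\Omega$. This is the infimum of $\sum|\Delta T|$ over finite chains whose consecutive points are chronologically related. In particular $d=\Delta T$ on chronological pairs.

**Lemma 2.3.**

1. *We have $|\tau(p,y)^2-\tau(p,z)^2|\le C\,(d(p,y)+d(y,z))\,d(y,z)$, and likewise in the first variable.*
2. *The rates of change of $T$ at any two points of a geodesic agree up to a factor $C$. If $a\ll y$ and $d(a,y)\le L\tau(a,y)$, then $\partial_\gamma\tau_a$ and $\partial_\gamma T$ agree up to a factor $C(L)$ for every geodesic $\gamma$ from $y$.*
3. *$d$ is a metric. If $y_l\to y$ and $z_l$ lies in the fiber of $y_l$, then $z_l\to y$ if and only if $d(y_l,z_l)\to0$. If $z_l\to z$ with $z$ near $y$, then $d(y,z)\le C\liminf d(y_l,z_l)$. Other choices of $a_0,b_0,\Omega$ give locally bi-Lipschitz equivalent metrics.*

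**Proof:** Let $p\ll y$ with $p\in\Omega$ or $p=a_0$, and let $\beta$ join $y$ to $b_0$. By (2.1), $\partial_\beta\operatorname{md}\tau_p\le C(T(y)-T(p))$. Lemma 2.2 then gives
$$(\operatorname{md}\tau_p)'\le C\,(T-T(p))\,T'$$
almost everywhere along future directed geodesics in $I^+(p)\cap\Omega$. Integration along chains yields the estimate in (1).

The case $p=a_0$ and its dual show that the rates of $T$ and $\tau_{a_0}$ are comparable. This gives the dual of (1). Up to bounded factors the first rate is nonincreasing and the second is nondecreasing, which proves the first claim of (2). The second claim follows from (1) and from the dual of Lemma 2.2, applied to $-T$ and $a$.

By (1), the ball of radius $\theta$ about $y$ lies in a diamond whose tips are at distance $C\theta$ from $y$ on geodesics to $a_0$ and $b_0$. Conversely, the diameter of a diamond is at most twice its $T$-height. This gives the first three claims of (3). For the last one, apply Lemma 2.2 to the function $\tau_{a_0}$ of the other choice. ∎

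Consequently timelike curves parametrized by $T$ are equicontinuous, also across fibers.

**Definition 2.4.** A pair $(a,b)$ in $\Omega$ with $a\ll y\ll b$ is a *$\delta$-frame* at $y$ if
$$\tau(a,b)-\tau(a,y)-\tau(y,b)<\delta\min\{\tau(a,y),\tau(y,b)\}.$$
It is an *$(L,\delta)$-frame* if also $d(a,y)<L\tau(a,y)$ and $d(y,b)<L\tau(y,b)$.

These conditions are open in $y$.

**Lemma 2.5.** *If $(a,b)$ is a $\delta$-frame at $y$ with $\delta\le1/9$, then $|\partial_\gamma\tau_a+\partial_\gamma\tau^b|\le C\sqrt\delta\,|\partial_\gamma\tau_a|$ for every geodesic $\gamma$ from $y$.*

**Proof:** By (2.1), $\partial_\beta\tau_a\le1+C\delta$ for geodesics $\beta$ to $b$. Lemma 2.2 with $c=1$ and $R=\delta^{-1/2}$ gives $|\tau_a'|\le(1+C\sqrt\delta)|(\tau^b)'|$ almost everywhere on $\gamma$ near $y$. Combine this with its dual and pass to the endpoint by semiconvexity. ∎

### 2.3 Gradient curves

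The next construction follows its metric analogue [Pet07]. For Lorentzian gradient flows see also [BGMV26, GGM+26].

A *convex time function* is a continuous function $U$ on a diamond $V\subseteq\Omega$ which is convex along geodesics and has $\Delta U/\Delta T$ between two positive constants. Set
$$m_U(y)=\inf_{z\gg y}\frac{U(z)-U(y)}{\tau(y,z)}.$$
This function is upper semicontinuous on the total space. By convexity it is also the lower limit as $z\to y$. A *gradient curve* is a future directed timelike curve satisfying $\tau\ge\int dU/m_U$ on every subinterval.

**Proposition 2.6.** *Each point of $V$ is the initial point of exactly one inextendible gradient curve $\alpha$ in $V$, and $\alpha$ depends continuously on that point. Moreover $m_U(\alpha(s))\le m_U(\alpha(s'))$ for almost every $s$ and all $s'>s$.*

**Proof:** Write $m=m_U$ and let $c>m$ be continuous. From every point one can make an arbitrarily short step with $\Delta U<c\tau$, and this condition is open. On compact sets we thus get polygons with steps that are arbitrarily short but bounded below. Let the mesh tend to $0$ and then let $c\downarrow m$. This produces a gradient curve. Limits of gradient curves are gradient curves by Fatou's lemma, so continuity will follow from uniqueness.

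Suppose that $x\ll y_j\to x$ and $\Delta U/\tau(x,y_j)\to m:=m(x)$. Let $z$ be chronologically related to $x$, let $\ell$ be the time separation from $z$, and put $q=(U(z)-U(x))/\ell(x)$. We claim that
$$\liminf\frac{\ell(y_j)-\ell(x)}{\tau(x,y_j)}\ge-\frac qm. \tag{2.2}$$

Let $\gamma$ join $x$ to $y_j$, where $\Delta U/\tau\le m+\varepsilon^2$, and put $\lambda=\partial_\gamma\ell$. Let $v$ lie on a geodesic from $\gamma(s)$ to $z$, at distance $\varepsilon s$ from $\gamma(s)$. For small $\varepsilon$, Lemma 2.3 gives $x\ll v$. By the reverse triangle inequality, the separation from $v$ has right derivative at most $\lambda+o(1)$ at $\gamma(s)$, as $s\to0$. So (2.1), based at $\gamma(s)$, gives
$$\tau(x,v)^2\ge s^2(1-2\varepsilon\lambda+\varepsilon^2-o(1)).$$
On the other hand, convexity gives
$$m\,\tau(x,v)\le U(v)-U(x)\le s(m+\varepsilon^2+\varepsilon q+o(1)).$$
Hence $\lambda\ge-q/m-O(\varepsilon)$, and (2.2) follows from convexity of $\operatorname{md}\ell$.

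Parametrize gradient curves by $ds=dU/m^2$. At almost every $s$ the increments over $[s,s+h]$ are $\Delta U=m^2h+o(h)$ and $\tau=mh+o(h)$. Let $\alpha,\beta$ be gradient curves with $\alpha(s)\ll\beta(s)$, and let $z$ be a midpoint of these points. By (2.2) and the reverse triangle inequality, almost everywhere
$$\frac d{ds}\tau(\alpha,\beta)\ge\frac{U(\alpha)+U(\beta)-2U(z)}{\tau(\alpha,\beta)/2}\ge0 .$$
If $\alpha(0)=\beta(0)$, it follows that $\alpha(s)\ll\beta(s+h)$ and $\beta(s)\ll\alpha(s+h)$ for all $h>0$. Hence $\alpha=\beta$. Taking $\beta=\alpha(\cdot+h)$ and $h\to0$ shows that $m\circ\alpha$ is nondecreasing on a set of full measure. Upper semicontinuity gives the last assertion. ∎

### 2.4 Flows

**Definition 2.7.** A *flow* on a locally closed set $E\subseteq\mathcal X$ is a partition of $E$ into timelike curves without endpoints in $E$, called orbits, such that uniform limits in $E$ of orbit segments are orbit segments.

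By equicontinuity, orbits depend continuously on their initial points. A *cross-section* is a level set of a locally defined continuous function which strictly increases along timelike curves. Each point has a neighborhood of the form (interval) × (cross-section) whose lines are pieces of orbits. Cross-sections through two points of one orbit are locally homeomorphic over $P$.

A *lens* is a relatively compact set $\{\tau_p>c\}\cap\{\tau^q>c\}$, where $c$ is a positive continuous function on the base. Lenses form a basis of $\mathcal X$.

**Lemma 2.8.** *Let $D_1,D_2,\dots$ be lenses forming a locally finite cover of $E$, and let $\mathcal O_j$ be a flow on a neighborhood of $\bar D_j\cap E$ in $E$. Then there is a flow on $E$ which follows $\mathcal O_j$ in the cell $D_j\setminus\bigcup_{i<j}D_i$. An orbit meets this cell in at most $j$ intervals.*

**Proof:** Along a timelike curve, each function $\tau_p-c$ or $\tau^q-c$ vanishes at most once, and changes sign there in a prescribed direction. This gives the last claim. It also shows that the cell in which a timelike curve runs just after, or just before, a point $y$ depends only on $y$. So exactly one curve through $y$ follows the prescribed flows.

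A limit of segments of such curves consists of finitely many segments of the $\mathcal O_j$, hence is timelike. It therefore meets the lens boundaries in finitely many points. Elsewhere it follows the prescribed flow. ∎

Let $\mathcal C_{-1}=\{\emptyset\}$, and let $\mathcal C_j$ consist of the metrizable spaces locally homeomorphic to open subsets of cones over compact members of $\mathcal C_{j-1}$. We call members of these classes *locally conical*. Stratified by the maximal number of Euclidean factors of a conical neighborhood, they are CS sets in the sense of [Sie72]; compare the MCS spaces in [Kap07]. A map is a *submersion* if near each point it is equivalent, over the target, to the projection of a product.

**Theorem 2.9** (Siebenmann [Sie72, Thm. 5.4, Cor. 6.14]). *A proper submersion of metrizable spaces with locally conical fibers is a locally trivial bundle.*

## 3 Blow-ups

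Fix a nonprincipal ultrafilter. Limits in $l$, the symbol $o(\cdot)$, and the phrase "most $l$" refer to it. An estimate valid for every choice of a sequence of points holds uniformly for most $l$.

A *blow-up sequence* consists of points $x_l$ in a compact subset of $\Omega$, $(L,\delta_l)$-frames $(a_l,b_l)$ at $x_l$ with $\delta_l\to0$, and scales
$$r_l=o\big(\min\{\tau(a_l,x_l),\tau(x_l,b_l)\}\big).$$
We put $t=\tau_{a_l}-\tau_{a_l}(x_l)$ and usually drop the index $l$. The *blow-up* is the ultralimit of the fibers with metrics $d/r_l$ and base points $x_l$. Functions are normalized to vanish at $x_l$ and divided by $r_l$. By Lemma 2.3, $\tau$ and $t$ pass to the limit. Moving the base points by $O(r_l)$ and decreasing the scales gives another blow-up sequence.

### 3.1 Splitting

The following is a version, adapted to our purposes, of the splitting theorems in [BORS23, GGM+26].

**Proposition 3.1.** *Every blow-up is a Lorentzian product $\mathbb R\times Y$ with time coordinate $t$, where $Y$ is a complete geodesic space of nonnegative Alexandrov curvature. The limit of $d$ is bi-Lipschitz to the product metric.*

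**Proof:** By Lemma 2.5, $\tau_a$ and $-\tau^b$ have the same limit $t$. Along a limit geodesic the first limit is convex and the second concave. So $t$ is affine there, and the initial derivatives converge to its slope. On chronological pairs we have $\tau\le\Delta t$ and $d\le C\Delta t$.

Call a chronological pair *vertical* if $\tau=\Delta t$. The geodesics to $a_l$ and $b_l$ give a vertical line through every point. For chronologically related points put $D^2=(\Delta t)^2-\tau^2$.

Let $y,y'$ form a vertical pair with $h=t(y')-t(y)$, and let $p$ be chronologically related to both, in any order. Let $\gamma$ be a limit geodesic from $y$ to $p$, of length $\ell$, along which $t$ has slope $\kappa$. According to the sign of $h$, either $(a_l,y'_l)$ or $(y'_l,b_l)$ is an $o(1)$-frame at $y_l$. By Lemma 2.5 and (2.1), the squared separation of $p$ and $y'$ is at least $h^2-2h\kappa\ell+\ell^2$. This says that $D(p,y')\le D(p,y)$, and by symmetry equality holds.

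It follows that $D$ is constant on all chronologically related pairs taken from two given vertical lines. Such pairs exist, with $D\le Cd$, by Lemma 2.3(1). By continuity $\tau=\sqrt{(\Delta t)^2-D^2}$ if $\Delta t>D$, and $\tau=0$ otherwise. Transitivity of $\ll$ gives the triangle inequality for $D$, and a common future point gives $d\le C(D+|\Delta t|)$. So the blow-up is $\mathbb R\times Y$ with $Y=(\{t=0\},D)$.

Limit geodesics project to shortest paths of constant speed, and any two points of $Y$ are joined by such a path. Convexity of $\tau(p,\gamma(s))^2-s^2$, with $p$ far in the past, is the comparison inequality for curvature $\ge0$ along these paths. The usual derivation of the four-point condition uses only these paths and their subpaths. ∎

We write points as $y=(t,\bar y)$, the base point as $(0,o)$, and distances in $Y$ as $|\bar y\bar z|$. A limit geodesic has a *slope* $\kappa=|dt/ds|\ge1$ and spatial speed $\sigma=\sqrt{\kappa^2-1}$.

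Suppose that $e^{\lambda_lu_l}$ is convex along geodesics, with $\lambda_l>0$ and $\lambda_lr_l$ bounded. Then convexity gives
$$\lim\partial_{\gamma_l}u_l\le\partial_\gamma u \tag{3.1}$$
for the limits $u$ and $\gamma$.

### 3.2 Signals

**Definition 3.2.** A *signal* is a function on a diamond in $\Omega$ of the form $u=\max_{i\in I}(\tau_{p_i}+c_i)$. Here $I$ is compact, $p_i\in\Omega$ and $c_i\in\mathbb R$ depend continuously on $i$ and on the point of the base, and all $p_i$ lie in the chronological past of the diamond. A *characteristic* at $y$ is a geodesic from $y$ to a maximizing $p_i$.

We have $\Delta u\ge\tau$, with equality along characteristics. The function $e^{\lambda u}$ is convex along geodesics when $\lambda\ge C/\inf\tau_{p_i}$. Limits of characteristics are characteristics, and $\partial_\gamma u$ is upper semicontinuous in $\gamma$.

Along a blow-up sequence, a signal is *remote* if it is defined on balls about $x_l$ of radius $R_lr_l$ with $R_l\to\infty$, on which $\tau_{p_i}/r_l\to\infty$ and $d/\tau$ is bounded along characteristics. It *has slope $\kappa$* if all its limit characteristics do. In that case we also speak of characteristics of $f=\kappa t-u$.

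**Lemma 3.3.** *Let $u$ be the limit of a remote signal. If a limit characteristic at $y$ has slope $\kappa$ and spatial direction $\xi$, then*
$$u(z)-u(y)\ge\kappa\,(t(z)-t(y))+\sigma|\bar y\bar z|\cos\angle(\xi,\eta) \tag{3.2}$$
*for every $z$ and every direction $\eta$ from $\bar y$ to $\bar z$. If the signal has slope $\kappa$, then $f=\kappa t-u$ is a concave $\sigma$-Lipschitz function on $Y$, independent of $t$.*

**Proof:** The characteristic is a ray $\gamma$, and $u(z)\ge u(y)-s+\tau(\gamma(s),z)$. As $s\to\infty$, the right side tends to
$$u(y)+\kappa(t(z)-t(y))-\sigma B(\bar z),$$
where $B(\bar z)=\lim_{R\to\infty}(|\bar\gamma(R)\bar z|-R)$ is the Busemann function of the projected ray. Hinge comparison gives (3.2). It also follows that $f$ is independent of $t$ and is a minimum of concave functions $\sigma B+\mathrm{const}$. ∎

Suppose that $\partial_\gamma f_l\ge c-o(1)$ for all characteristics of another remote signal, on the balls above. Integration shows that $f$ then grows at rate at least $c$ along the limit characteristics.

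**Example 3.4.** Let $\xi$ be the direction of a shortest path from $o$, and let $W$ be an interior point of it at distance $e$. Choose $p_l\to(-\sqrt2e,W)$ and put $w_\xi=\sqrt2t-\tau_{p_l}+\mathrm{const}$, vanishing at $x_l$. The limit of $w_\xi$ is
$$|W\bar y|-e+O(t^2+|o\bar y|^2).$$
At points within distance $o(r_l)$ of $x_l$, its characteristics converge to the geodesic of slope $\sqrt2$ with direction $\xi$. So $\tau_{p_l}$ is remote of slope $\sqrt2$ at every scale $o(r_l)$.

### 3.3 Axes and dimension

**Lemma 3.5.** *Along a blow-up sequence, let $f_j=\kappa_jt-u_j$ for $1\le j\le k$ and $w_\nu=\sqrt2t-u'_\nu$ for $1\le\nu\le N$ vanish at $x_l$. Assume that the signals are remote, with these slopes, at every scale $o(r_l)$. For $c>0$ put*
$$\varphi=\min_\nu w_\nu+\frac1{4N}\sum_\nu w_\nu+\frac2c\sum_j\min\{0,f_j\}.$$
*Suppose that the limit of $\varphi$ is at most $o(|t|+|o\bar y|)$ near $(0,o)$. Suppose also that within distance $o(r_l)$ of $x_l$:*

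- *(a) $\partial_\gamma f_j\ge-o(1)$ along characteristics of $f_i$ for $i\neq j$;*
- *(b) $\partial_\gamma f_j\ge c-o(1)$ along characteristics of $w_\nu$, and $\partial_\gamma w_\nu\ge c-o(1)$ along characteristics of $f_j$.*

*Then there are $\rho=\rho_l=o(r_l)$ and neighborhoods $P_l$ of $\pi(x_l)$ with the following properties for most $l$. Each fiber over $P_l$ contains a timelike curve $\alpha(s)$, $|s|\le\rho/2$, depending continuously on the fiber, with $t(\alpha(s))=s$ and $f_j\circ\alpha=0$. In the fiber of $x_l$ we have $d(x_l,\alpha(0))=o(\rho)$. In every blow-up at points of $\alpha$, at scales at most $\rho$, the limit of $\alpha$ is vertical and lies over a maximum point of the limit of $\varphi$.*

We call $\alpha$ the *axis*.

**Proof:** Let $\rho/r_l\to0$ so slowly that the limit of $\varphi$ at scale $\rho$ is nonpositive. This limit is independent of $t$ by Lemma 3.3. Let $x^-$ be a section converging to $(-1,o)$ at this scale. Choose diamonds $V_l$ containing the balls of radius $R_l\rho$ about $x_l$, with $R_l\to\infty$ slowly.

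By semicontinuity we can choose $P_l$ so small that the hypotheses on the signals hold on $V_l$ over $P_l$, up to errors $o(1)$. We can also arrange $\varphi\le o(\rho)$ on $V_l$ and $\varphi(x^-)=o(\rho)$. The argument below then applies to any sequence of fibers over $P_l$.

For a suitable bounded $M$, the function $U=Mt-\varphi$ equals
$$t+\max_\nu u'_\nu+\frac1{4N}\sum_\nu u'_\nu+\frac2c\sum_j\max\{\kappa_jt,u_j\}.$$
Among increasing functions, the inequality $v''\ge-\lambda(v')^2$ is preserved by sums and maxima. So $e^{\lambda U}/\lambda$ is a convex time function for some $\lambda=o(1/(R_l\rho))$. Its increments are $(1+o(1))\Delta U$. Let $m$ be its slope function from Section 2.3, and let $\alpha$ be its gradient curve from $x^-$, parametrized by $t$. Testing with vertical pairs gives $m\le M+o(1)$ along $\alpha$.

Fix $\theta>0$. We claim that $m\ge M-o(1)$ on the part of $\alpha$ where $t\ge(\theta-1)\rho$. Otherwise Proposition 2.6 gives $m\le M-c'$, with $c'>0$, almost everywhere on the preceding segment. On that segment $\Delta U\ge M\Delta t-o(\rho)$, which forces $\tau>\Delta t$. This is impossible.

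In any blow-up at points $y$ of this part of $\alpha$ we therefore have
$$M\Delta t-(\varphi(\bar z)-\varphi(\bar y))\ge M\sqrt{(\Delta t)^2-|\bar y\bar z|^2}\qquad(z\gg y).$$
Letting $\Delta t\to\infty$ shows that $\bar y$ maximizes $\varphi$. Thus $\varphi$ is constant along the limit of $\alpha$, and $\tau\ge\Delta U/M=\Delta t$ there. So the limit is vertical. At scale $\rho$, letting $\theta\to0$ shows that it lies over $o$.

Finally suppose that $f_j(y)\ne0$ at such a point, and blow up at a scale $o(|f_j(y)|)$. If $f_j(y)<0$, then $\varphi$ grows at rate at least $2-5/4$ along a characteristic of $w_1$. If $f_j(y)>0$, the $j$-th term of $\varphi$ is absent, and $\varphi$ grows at rate at least $c$ along a characteristic of $f_j$. Both cases contradict maximality. ∎

**Proposition 3.6.** *To each Alexandrov spacetime $X$ belongs an integer $n(X)\le\dim X$ with the following property. In a family all of whose fibers have $n(X)=n$, every blow-up satisfies $\dim Y=n-1$.*

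**Proof:** A *$k$-cube* is a topological embedding of $[0,1]^k$ into a fiber whose inverse is $d$-Lipschitz. Let $n(X)$ be the largest $k$ for which $X$ contains a $k$-cube. Consider a blow-up with $x_l\to x$.

*(i) If $\dim Y\ge k$, then fibers of the $x_l$ contain $(k+1)$-cubes arbitrarily near $x$.* For $k=0$ take geodesics. Otherwise $Y$ has $(k,\delta)$-strained points for every $\delta$. Moving the base points to lifts of these, shrinking the scales, and taking a diagonal sequence, we may assume $Y=\mathbb R^k\times Y'$.

Use Example 3.4 with the directions $-e_j$ to define $f_j$, and with $k^{-1/2}\sum e_j$ to define $w_1$. By (3.1), Lemma 3.5 applies with $c=k^{-1/2}$ to the functions $f_j-v_j$ on $\mathcal X\times\mathbb R^k$. The resulting map $(s,v)\mapsto\alpha_v(s)$ has the Lipschitz left inverse $(t,f_1,\dots,f_k)$.

*(ii) If $\Omega\cap I^\pm(x)$ contains a $k$-cube, then $\dim Y\ge k-1$.* Suppose the cube lies in $I^+(x)$. For each point $z$ of it, choose geodesics $\gamma_l$ from $x_l$ to points $z_l\to z$. Put $J(z)=(\tau(x,z),\overline{\gamma(1)})\in\mathbb R\times Y$, where $\gamma$ is the limit geodesic in the blow-up.

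Let $J(z)$ and $J(z')$ be $\theta$-close, with $\theta$ small. For a large fixed $A$, a computation in the product gives
$$\tau(\gamma(1-A\theta),\gamma'(1))^2\ge(A^2-CA)\theta^2 .$$
So the comparison angle $\omega$ of these two points at the base point satisfies $\cosh\omega-1\le CA\theta^2$.

Now let $s$ increase from $r_l$. As long as $\gamma_l((1-A\theta)s)\ll\gamma'_l(s)$, triangle comparison shows that their comparison angle does not increase. By the law of cosines their separation satisfies
$$\operatorname{md}\tau\ge\operatorname{md}(A\theta s)-CA\theta^2s^2>0 .$$
So the relation persists until one of the geodesics ends. The same holds with $z$ and $z'$ interchanged. Hence $d(z_l,z'_l)\le C\theta$, and $d(z,z')\le C\theta$ by Lemma 2.3(3). Thus a subset of $\mathbb R\times Y$ has a locally Lipschitz map onto $[0,1]^k$, which proves (ii).

Interior points of geodesics have $\delta$-frames for all $\delta$. So every point is a limit of base points of a blow-up sequence. In a single space, the set of points at which $n(X)$-cubes accumulate is closed and nonempty. By (i) and (ii) it contains all nearby points chronologically related to one of its points. Applying this twice shows that it is open, so it is all of $X$. The proposition now follows from (i) and (ii). ∎

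From now on all fibers have $n(X)=n$. We will see in Theorem 6.1 that $n(X)=\dim X$.

## 4 Regular systems

We work in $\Omega\times\Pi$, where $\Pi$ is an arbitrary open subset of a Euclidean space. A *system of rank $k$* consists of sections $a,b$, signals $u_1,\dots,u_k$ and numbers $\kappa_1,\dots,\kappa_k$. We put $t=\tau_a$ (up to a constant), $f_j=\kappa_jt-u_j$ and $E=\{f_1=\dots=f_k=0\}$.

**Definition 4.1.** The system is *$(\varepsilon,\delta)$-regular* at $y$ if $(a,b)$ is a $(1/\varepsilon,\delta)$-frame at $y$ and, when $k\ge1$, the following holds. There are a further signal $u_0$, the *witness*, and a number $\kappa_0$, with all $\kappa_i\in[1+\varepsilon,1/\varepsilon]$. Every characteristic $\gamma$ of $u_i$ at $y$, for $0\le i\le k$, satisfies
$$\partial_\gamma\tau_a<-\kappa_i+\delta,\qquad\partial_\gamma\tau^b<\kappa_i+\delta,$$
and, for $1\le j\le k$ with $j\ne i$,
$$\partial_\gamma u_j<-\kappa_i\kappa_j+\delta\quad(i\ge1),\qquad\partial_\gamma u_j<-\kappa_0\kappa_j-\varepsilon\quad(i=0).$$

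By semicontinuity this condition is open in $y$. Up to small errors, it says that $f_j$ does not decrease along the characteristics of the other $f_i$, and increases along those of the witness.

**Lemma 4.2.** *Let $\Sigma$ be an $(n-2)$-dimensional Alexandrov space of curvature $\ge1$ and let $R\subseteq\Sigma$ be closed and nonempty. For small $\theta$, a $\theta$-separated subset of $\{|\operatorname{dist}_R-\pi/2|\le10\theta\}$ has at most $C_n\theta^{3-n}$ points.*

**Proof:** For $n=2$ the set is empty. Otherwise slide its points towards $R$ along shortest paths, by each of the distances $30\theta j\le1$ with $j\in\mathbb N$. The reversed paths are gradient curves of $\operatorname{dist}_R$, whose flow is uniformly Lipschitz away from $R$ [Pet07]. So points slid by the same distance stay $c\theta$-separated. Points slid by different distances are $10\theta$-separated. Each original point thus contributes at least $c/\theta$ points to a $c\theta$-separated set, and such a set has at most $C\theta^{2-n}$ points. ∎

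**Theorem 4.3.** *For every $k\ge0$, $\varepsilon\in(0,1)$ and compact $Q\subseteq\Omega$ there is $\delta>0$ with the following property. If a system of rank $k$ is $(\varepsilon,\delta)$-regular at $x\in E\cap(Q\times\Pi)$, then on a neighborhood of $x$ in $E$:*

1. *there is a flow with $\tau\ge(1-\varepsilon)\Delta t$ along its orbits;*
2. *the map $(\pi,t):E\to P\times\Pi\times\mathbb R$ is a submersion with locally conical fibers.*

**Proof:** If regular systems of rank $k$ exist with $\delta\to0$, a blow-up has $k$ directions at mutual angles at least $\pi/2$, by (3.2). So the theorem is vacuous for large $k$, and we use downward induction.

Assume the theorem for $k+1$. Let systems of rank $k$ be $(\varepsilon,\delta_l)$-regular at $x_l\in E$, with $\delta_l\to0$. It suffices to prove (1) and (2) for most $l$.

*Step 1: the axis.* Choose $r_l$ so small that regularity holds on much larger balls and all signals are remote. Let $\Sigma$ be the space of directions at $o\in Y$. If $k\ge1$, the witness provides $\xi_0\in\Sigma$ with $df_j(\xi_0)\ge\varepsilon^2$ for all $j$. Put $c=\varepsilon^2/10$ and
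$$\mathcal W=\{\xi\in\Sigma:\ df_j(\xi)>c\text{ for all }j\}.$$
This set is open and nonempty, so it has positive $(n-2)$-dimensional measure. Take a maximal $\theta$-separated set $\xi_1,\dots,\xi_N$ of directions of shortest paths in $\mathcal W$. Then $N\ge c_1\theta^{2-n}$ with $c_1>0$ independent of $\theta$. Fix a small $\theta$ with
$$N>2C_n\theta^{3-n}. \tag{4.1}$$

Let $w_\nu=w_{\xi_\nu}$ as in Example 3.4. Condition (a) of Lemma 3.5 holds by regularity. Condition (b) follows from (3.1) and (3.2). Likewise, within distance $o(r_l)$ of $x_l$,
$$\partial_\gamma w_\mu\ge-\cos\theta-o(1)\quad\text{along characteristics of }w_\nu,\ \nu\ne\mu. \tag{4.2}$$

We check that $d\varphi(\xi)\le0$ for all $\xi\in\Sigma$. If some $df_j(\xi)\le-c$, then $d\varphi(\xi)\le5/4-2$. Otherwise, for $k\geq1$, move a quarter of the way from $\xi$ to $\xi_0$ in the tangent cone. By concavity the resulting direction lies in $\mathcal W$, and its angle with $\xi$ is at most $\pi/6$. For $k=0$ we have $\xi\in\mathcal W$ already. So some $\xi_\nu$ is within $\pi/3$ of $\xi$, and $d\varphi(\xi)\le-1/2+1/4$.

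Lemma 3.5 now gives $\rho$, $P_l$ and an axis $\alpha\subseteq E$. We shrink $P_l$ so that (4.2) holds over it too. (If $n=1$, then $k=N=0$ and we use $\varphi=0$. The proof of Lemma 3.5 is unchanged, and Step 2 shows that there are no points off the axis.)

*Step 2: distance from the axis.* Put
$$g(y)=\inf\big\{\sqrt2\,(t(y)-s)-\tau(\alpha(s),y):\ \alpha(s)\ll y\big\}.$$
Since $\tau\le\Delta t$, the expression in braces is at least $(\sqrt2-1)(t(y)-s)$. Thus $g\ge0$, and $g(x_l)=o(\rho)$. Consider the region $|t|\le\rho/10$, $g\le\rho/10$. There $g$ vanishes exactly on the axis.

Let $y_l$ be points of this region off the axis, and blow up at $y_l$ with scale $g(y_l)$. The axis becomes vertical over a point $\bar\alpha$, and its limit includes the times $[-4,0]$. The function $\sqrt2h-\sqrt{h^2-D^2}$ has the unique minimum $D$ at $h=\sqrt2D$. Hence $|\bar y\bar\alpha|=1$, and almost minimizing points $\alpha(s)$ converge to $(-\sqrt2,\bar\alpha)$.

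So for most $l$ the infimum is attained at all points of the region off the axis, always with $\tau\ge g/2$. Therefore the upper semicontinuous function $g$ is continuous, and the region is proper over $P_l$. Near $y_l$ we may restrict $s$ to an interval of length $g(y_l)/5$ around the optimal value. This exhibits $\sqrt2t-g$ as a signal. Its limit near $(0,\bar y)$ is $\sqrt2t-\operatorname{dist}_{\bar\alpha}$, up to a constant.

Add the function $f_{k+1}=g-v$, with a new parameter $v\in(0,\rho/10)$. The zero set of the new system is identified with
$$E^*=E\cap\{|t|<\rho/10,\ 0<g<\rho/10\}.$$

*Step 3: regularity on $E^*$.* Let $\varepsilon'=\min\{\theta,c\}/2$. We claim that the new system is $(\varepsilon',o(1))$-regular at every sequence of points $y_l\in E^*$, with some $w_\nu$ as witness.

Use the blow-up of Step 2, and let $R$ be the set of directions from $\bar y$ to $\bar\alpha$. The characteristics of $g$ have slope $\sqrt2$ and directions in $R$. Since $f_j(\bar y)=f_j(\bar\alpha)$, concavity gives $df_j\ge0$ on $R$. By (3.2), the characteristics of $f_j$ make angles at least $\pi/2$ with $R$, so $\operatorname{dist}_{\bar\alpha}$ has nonnegative derivative along them. In view of (3.1) and (b), it remains to find $\nu$ such that $\operatorname{dist}_{\bar\alpha}$ has derivative greater than $\theta$ along every limit characteristic of $w_\nu$ at $y$.

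Suppose there is no such $\nu$. Then each $w_\nu$ has a limit characteristic whose direction $\eta_\nu$ satisfies $-\cos\operatorname{dist}_R(\eta_\nu)\le\theta$. By (3.2),
$$h_\nu:=w_\nu(\bar\alpha)-w_\nu(\bar y)\le-\cos\operatorname{dist}_R(\eta_\nu)\le\theta .$$
Since $\bar\alpha$ maximizes $\varphi$ and all $f_j$ vanish at both points,
$$0\le\varphi(\bar\alpha)-\varphi(\bar y)\le\theta+\frac1{4N}\sum h_\nu .$$
Thus at least half of the $h_\nu$ are at least $-9\theta$. For these indices $|\operatorname{dist}_R(\eta_\nu)-\pi/2|\le10\theta$. The $\eta_\nu$ are $\theta$-separated by (4.2) and (3.2). By Proposition 3.6, the space of directions at $\bar y$ has dimension $n-2$. This contradicts Lemma 4.2 and (4.1).

*Step 4: conclusion.* For most $l$ the induction hypothesis applies at every point of $E^*$. By Lemma 2.8, the local flows combine to a flow on $E^*$ which preserves $g$. Adding the axes as orbits gives (1).

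The map $(\pi,t,g)$ on $E^*$ is a proper submersion with locally conical fibers. By Theorem 2.9 it is a bundle. Over $A\times(0,\rho/10)$, where $A$ is a small neighborhood of $(\pi(x_l),0)$, it is trivial with compact locally conical fiber $F$. Adding the axes gives an open subset of $E$ which contains $x_l$ and is homeomorphic over $A$ to $A\times C(F)$. This is (2). ∎

## 5 Flows through arbitrary points

In this section the base is a point or $\bar{\mathbb N}$. Fix $a_1\ll b_1$ in $\Omega$ and a diamond $\Omega_1\Subset I(a_1,b_1)$, and put $u=\tau_{a_1}$. On $\Omega_1$ the increments of $u$ and $T$ are comparable, and $\operatorname{md}u$ is a convex time function. Its gradient curves are characterized by $\tau\ge\int du/m$, where
$$m(y)=\liminf_{z\to y,\ z\gg y}\frac{\Delta u}{\tau(y,z)}\ \ge 1$$
is bounded and upper semicontinuous.

### 5.1 Approximation of the gradient semiflow

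**Definition 5.1.** A positive continuous function $c$ on an open set $G\subseteq\Omega_1$ is *attainable* if, for every open $G'\Subset G$ and every $\zeta>0$, there is a flow on $G'$ all of whose orbit segments satisfy
$$\tau\ge\int\frac{du}c-\zeta .$$
Let $\mathcal G$ be the union of the open sets on which some constant is attainable.

By Lemma 2.8, attainability is a local property. The set $\mathcal G$ does not change if $u$ is replaced by $-\tau^{b_1}$. By Theorem 4.3 with $k=0$, for each $L$ there is $\delta$ such that $\mathcal G$ contains all points with an $(L,\delta)$-frame.

For $\kappa\ge1$, call $y$ a *$(\kappa,\delta)$-point* if it has a $\delta$-frame $(a,b)$ with $\tau(a,b)<\delta$ and $|\Delta u/\tau-\kappa|<\delta$ on both $(a,y)$ and $(y,b)$. These points form an open set.

**Lemma 5.2.** *Let a timelike curve, parametrized by $u$, satisfy $\tau\ge\Delta u/A$. Then almost every one of its points is, for some $\kappa\le A$, a $(\kappa,\delta)$-point for all $\delta$.*

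**Proof:** This is the almost everywhere existence of the causal speed (cf. [BBC+24]). The $\tau$-length $L_\tau$ is additive and Lipschitz, so it has a derivative $1/\kappa\in[1/A,1]$ almost everywhere. Take a partition which computes $L_\tau$ up to $\varepsilon$. Then $\sum(\tau-L_\tau)\le\varepsilon$ for any disjoint intervals avoiding the partition points. By Vitali's covering lemma, $\tau-L_\tau=o(\Delta u)$ on intervals shrinking to almost every point. The points with parameters $u\pm h$ then form the required frames. ∎

**Lemma 5.3.** *Given $A\ge1$ and $\eta\in(0,1)$, there are $\delta,c_0>0$ with the following property. Near every $(\kappa,\delta)$-point $y$ with $\kappa\le A$, the constant $\kappa+\eta$ is attainable. If $m(y)<\kappa-\eta$, then so is $\kappa-c_0$.*

**Proof:** Consider $(\kappa_l,\delta_l)$-points $y_l$ with $\delta_l\to0$ and $\kappa_l\to\kappa$. It suffices to prove the assertions for most $l$, with $c_0$ depending only on $A$ and $\eta$.

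In any blow-up at such points, convexity along the two legs of the frame gives $u(z)-u(y)\le\kappa(t(z)-t(y))$ on the whole vertical line through $y$. By (3.2), every limit characteristic of $u$ at $y$ then has slope $\kappa$. The same holds at nearby points. So at sufficiently small scales $u$ is remote of slope $\kappa$, and its limit is $\kappa t-f$.

Theorem 4.3 with $k=0$ gives flows $\mathcal O_0$ near $y_l$ with $\tau\ge(1-o(1))\Delta t$. Their orbits are vertical in the blow-ups. So $\Delta u\le(\kappa+o(1))\tau$ on short segments, and therefore on all segments. This proves the first assertion.

Now let $m(y_l)<\kappa_l-\eta$. Choose $z_l\gg y_l$ very close to $y_l$ with $\Delta u<(\kappa_l-\eta)\tau$, and blow up at scale $\tau(y_l,z_l)$. In the limit
$$f(\bar z)-f(\bar y)\ge\kappa(\Delta t-1)+\eta\ge\eta\,\Delta t\ge\eta|\bar y\bar z| .$$
So $df(\xi)\ge\eta$ for a direction $\xi$ towards $\bar z$.

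Choose $\varepsilon=\varepsilon(A,\eta)\le\eta/2$ small. Let $\delta_1$ be given by Theorem 4.3 for $k=1$, and put $v=\min\{\delta_1,\eta\}/2$. Consider the function $(\kappa-v)t-u-s$, with parameter $s\in\mathbb R$. By (3.1), it forms an $(\varepsilon,\delta_1)$-regular system at $y_l$ with witness $w_\xi$. We obtain a flow $\mathcal O_1$ near $y_l$ along which $\Delta u=(\kappa-v)\Delta t$.

Put $\mu=v/(2A)$. Follow $\mathcal O_0$ and $\mathcal O_1$ alternately, on $t$-slabs of heights $(1-\mu)h$ and $\mu h$. This gives a flow, as in Lemma 2.8. For very small $h$, blow up one period at scale $h$. The spatial displacement is at most $\mu$, because $\mathcal O_0$ is vertical and $\mathcal O_1$ is timelike. Hence over one period
$$\frac{\Delta u}\tau\le\frac{\kappa-\mu v}{\sqrt{1-\mu^2}}+o(1)\le\kappa-\frac{\mu v}2+o(1).$$
Incomplete periods contribute an error $O(h)$. Take $c_0=\mu v/3$. ∎

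**Proposition 5.4.** *Every continuous function $c>m$ is attainable on $\mathcal G$.*

**Proof:** The claim is local. So it suffices to attain a constant $A_*$ on an open set $G$ on which $m<A_*-2\eta$ and some constant $A_0$ is attainable. Take $\delta$ and $c_0$ from Lemma 5.3 for $A_0$ and $\eta$. We show that if $A\in(A_*,A_0]$ is attainable on $G$, then so is $A'=\max\{A_*,A-c_0\}$. Finitely many repetitions then finish the proof.

Let $O$ be the open set of $(\kappa,\delta)$-points in $G$ with $\kappa\le A$. Then $A'$ is attainable on $O$. Indeed, use the first part of Lemma 5.3 if $\kappa\le A_*-\eta$, and the second part otherwise.

Given $G'\Subset G$, exhaust $O\cap\bar G'$ by compact sets $Q_i$. Apply Lemma 2.8 to a finite cover of $\bar G'$ whose first lenses cover $Q_i$ and lie compactly in $O$. Use flows attaining $A'$ on these lenses and flows attaining $A$ on the others, with total error less than $1/i$.

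As $i\to\infty$, any limit of orbit segments satisfies $\tau\ge\Delta u/A$ everywhere, and $\tau\ge\Delta u/A'$ on subintervals in $O$. By Lemma 5.2 it spends almost all its time in $O$. The reverse triangle inequality then gives $\tau\ge\Delta u/A'$ everywhere. By compactness, the flows satisfy this inequality with errors tending to $0$. ∎

### 5.2 Removing the exceptional set

**Lemma 5.5.** *For $x\in\Omega_1$ and $A\ge1$, all points $y\gg x$ sufficiently near $x$ with $\Delta u\le A\tau(x,y)$ lie in $\mathcal G$.*

**Proof:** Suppose that $y_j\to x$ are such points outside $\mathcal G$. Pass to a rapidly converging subsequence, so that $y_j\ll y_i$ for $i<j$ and $d/\tau$ is bounded on these pairs. There is $\delta>0$ such that $(x,y_i)$ is never a $\delta$-frame at $y_j$. That is,
$$\tau(x,y_i)-\tau(y_j,y_i)\ge(1+\delta)\,\tau(x,y_j).$$

Take any blow-up with base points $x_l\to x$ in the fiber of $x$. Geodesics from $x_l$ to $y_j$ converge to rays with bounded slopes $\kappa_j$ and directions $\xi_j$. By convexity, the limit of $\tau^{y_i}$ decreases at rate at least $1+\delta/2$ along the $j$-th ray. The dual of (3.2) gives
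$$\kappa_i\kappa_j-\sigma_i\sigma_j\cos\angle(\xi_i,\xi_j)\ge1+\delta/2\qquad(i<j).$$
The space of directions is compact by Proposition 3.6. So the left side is arbitrarily close to $1$ for suitable $i<j$, a contradiction. ∎

**Theorem 5.6.** $\mathcal G=\Omega_1$.

**Proof:** Suppose that $B=\Omega_1\setminus\mathcal G$ is nonempty. If $B$ meets a fiber over an isolated point of the base, restrict to that fiber. So we may assume that $B$ lies in one fiber.

*Step 1: separating future and past.* Choose continuous functions $c_i\downarrow m$ with $c_i>m$, and their time duals for $\tau^{b_1}$. Take $A$ so large that flows attaining any of these functions attain the constant $A$, with the same error. Write $x\prec y$ if $x\ll y$ and $\Delta u\le2A\tau(x,y)$. This relation is transitive.

For each $j$, consider the set of $x\in B$ for which no $y\in B$ satisfies $x\ll y$ and $\Delta u<\min\{3A\tau,1/j\}$. These sets are closed in $B$, and they cover $B$ by Lemma 5.5. By Baire's theorem there is a diamond $V\Subset\Omega_1$ meeting $B$ such that no two points of $B_0=B\cap\bar V$ are related by $\prec$.

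Let $N^+$ and $N^-$ be the future and past of $B_0$ with respect to $\prec$. The sets $N^+$, $N^-$ and $B_0$ are pairwise disjoint, and $N^\pm\cup B_0$ are closed. Cover $V\setminus B$ by a locally finite sequence of lenses $D_j\Subset V\setminus B$, each of which misses $N^-$ or $N^+$.

If $D_j$ meets $N^+$, use Proposition 5.4 to choose a flow $\mathcal O_j$ near $\bar D_j$ attaining some $c_{i(j)}$ with error $\zeta_j$. Otherwise use the dual proposition. Let $\Delta T\le C_0\Delta u$, and fix $\zeta>0$. We require
$$j\zeta_j\le2^{-j}\min\{\zeta,\ d(D_j,B_0)/(2AC_0)\}. \tag{5.1}$$
Here the distance is infinite if $D_j$ misses the fiber of $B_0$.

*Step 2: the inductive choice.* Suppose that $\mathcal O_1,\dots,\mathcal O_k$ have been chosen. Consider curves which follow these flows in the first $k$ cells, and are gradient curves outside $D_1\cup\dots\cup D_k$. Such a curve is determined by its initial point, by Proposition 2.6 and the proof of Lemma 2.8.

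By compactness there are $i_k$ and $\zeta'_k>0$ with the following property. Let two timelike curves in $\bar V$, parametrized by $u$, have the same initial point. Suppose that they follow the chosen flows in the first $k$ cells, and satisfy $\tau\ge\int du/c_{i_k}-\zeta'_k$ on intervals outside them. Then they stay within distance $1/k$ of each other.

We require $i(j)\ge i_k$ for $j>k$, and $\sum_{j>k}j\zeta_j\le\zeta'_k$, together with the dual conditions. Lemma 2.8 now gives a flow on $V\setminus B$.

*Step 3: orbits from $B$.* Suppose that an orbit has past endpoint $x\in B\cap V$ and passes through $y$. The lenses it meets before $y$ are within distance $C_0\Delta u$ of $x$. By (5.1),
$$\tau(x,y)\ge\frac{\Delta u}A-\frac{\Delta u}{2A}.$$
So the orbit lies in $N^+$ and cannot end in $B$.

The same estimate holds for orbits starting at points of the gradient curve from $x$. Letting these points tend to $x$ shows that some orbit has past endpoint $x$. Any two such orbits meet only lenses which meet $N^+$. By Step 2 they stay within $1/k$ of each other for every $k$, so they coincide. Dually, exactly one orbit has future endpoint $x$.

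Joining these pairs of orbits partitions $V$ into timelike curves without endpoints in $V$. They satisfy $\tau\ge\Delta u/A-\zeta$.

*Step 4: continuity.* Let $\beta$ be a limit of segments of these curves. Outside $B$ it follows orbits, and no orbit joins two points of $B$. So $\beta^{-1}(B)$ is connected. Suppose it were a nondegenerate interval. On that interval the approximating segments would eventually miss each fixed lens. Their errors would tend to $0$, giving $\tau\ge\Delta u/A$ between points of $B_0$. This is excluded. Hence $\beta$ is a segment of one of our curves.

We have constructed a flow on $V$ for every $\zeta$. So $A$ is attainable on $V$, contradicting $V\cap B\neq\emptyset$. ∎

## 6 Topological structure

### 6.1 Conical neighborhoods

**Theorem 6.1.** *Let $X$ be an Alexandrov spacetime of covering dimension $n$. Then $n(X)=n$, and $X$ carries a flow. Every $x\in X$ has an open neighborhood homeomorphic to $\mathbb R\times C(\Sigma)$, where $\Sigma$ is a compact $(n-2)$-dimensional Alexandrov space of curvature $\ge1$. The lines $\mathbb R\times\{z\}$ are timelike, and $x$ lies on the line over the vertex.*

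As usual, $\Sigma$ consists of one or two points if $n=2$, and is empty if $n=1$.

**Proof:** A global flow exists by Theorem 5.6 and Lemma 2.8. For the moment let $n=n(X)$.

We claim that for each $L$ there is $\delta$ with the following property. At every point of $\Omega_1$ with an $(L,\delta)$-frame, cross-sections are locally homeomorphic to open subsets of $(n-1)$-dimensional Alexandrov spaces.

Otherwise, blow up along counterexamples $y_l$ with $\delta_l\to0$. The limit $\mathbb R\times Y$ is proper. So a subsequence converges to it in the pointed Gromov–Hausdorff sense, with $\tau$ converging uniformly on bounded sets. The product $\mathbb R\times Y$ is an Alexandrov spacetime with $K=0$ [AGKS23]. Its blow-up at $(0,o)$ is $\mathbb R\times T_oY$, so $n(\mathbb R\times Y)=n$. Since $d\le C\Delta t$ on chronological pairs, the spaces $(X,\tau/r_l)$ and $\mathbb R\times Y$ form a family over $\bar{\mathbb N}$.

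Apply Theorem 4.3(2) to this family, with $k=0$ and a frame on the vertical line through $(0,o)$. In the limit fiber the level sets of the corresponding function $t$ are graphs over $Y$. Since $y_l\to(0,o)$, for large $l$ a cross-section at $y_l$ is locally homeomorphic to an open subset of $Y$. This proves the claim.

Now let $x$ be arbitrary. Some constant $A$ is attainable near $x$. As $\zeta\to0$, the orbits from $x$ of the corresponding flows subconverge to a curve with $\tau\ge\Delta u/A$. By Lemma 5.2 this curve meets the open set of points with an $(L,\delta)$-frame, where $L=L(A)$. So one of those orbits does as well.

Hence cross-sections at $x$ are locally homeomorphic to open subsets of an $(n-1)$-dimensional Alexandrov space. By Perelman's theorem [Per91, Kap07], every point of such a space has a neighborhood pointed homeomorphic to the cone over its space of directions. The flow gives the required product neighborhood. In particular $\dim X=n(X)$. ∎

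### 6.2 Cauchy sets

A *Cauchy set* is a subset met exactly once by every inextendible timelike curve. This includes the Cauchy sets of [BGH21].

**Theorem 6.2.** *Every Alexandrov spacetime is homeomorphic to a product $\mathbb R\times S$ whose lines are inextendible timelike curves. The space $S$ is connected and is locally homeomorphic to the cones of Theorem 6.1. Every Cauchy set projects homeomorphically onto $S$.*

**Proof:** Let $S$ be the orbit space of a flow. Orbit segments with convergent endpoints lie in a compact set. This set is covered by finitely many small diamonds, each of which an orbit meets in an interval. So the segments subconverge, and the orbit relation is closed. The projection is open and embeds small cross-sections. Hence $S$ is a connected, locally compact, metrizable space with the stated local structure.

For a dense sequence $(p_j)$, the function $\sum2^{-j}\arctan\tau_{p_j}$ strictly increases along timelike curves. Together with the projection, it embeds $X$ as an open subset of $\mathbb R\times S$ which meets every line in a nonempty interval. Such a set is fiberwise homeomorphic to $\mathbb R\times S$.

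A Cauchy set $S'$ projects bijectively and continuously onto $S$. The inverse is continuous because $I^+(S')$ and $I^-(S')$ are open and disjoint. ∎

**Corollary 6.3.** *An Alexandrov spacetime of dimension at most $3$ is a topological manifold with (possibly empty) boundary. In dimension $4$ the same holds outside a locally finite family of disjoint inextendible timelike curves. Along these curves the space is locally homeomorphic to $\mathbb R\times C(\mathbb{RP}^2)$.*

**Proof:** A compact Alexandrov space of curvature $\ge1$ is a circle or an interval in dimension $1$. In dimension $2$ it is homeomorphic to $S^2$, $\mathbb{RP}^2$ or a disk [BGP92]. Vertices of cones over $\mathbb{RP}^2$ form a closed discrete subset of $S$. ∎

### 6.3 Stability

**Theorem 6.4.** *Let $X_l\to X_\infty$ in the sense of Definition 2.1, where all spaces are Alexandrov spacetimes of the same dimension. Suppose that $X_\infty$ has a compact Cauchy set $S'$. Then for all large $l$, the space $X_l$ is homeomorphic to $X_\infty$, and its Cauchy sets are homeomorphic to $S'$.*

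**Proof:** As in the proof of Theorem 6.1, Theorem 5.6 and Lemma 5.2 connect each point of the total space, by an orbit of a local flow, to a point where Theorem 4.3 applies with $k=0$. So the restriction of $\pi$ to any cross-section is a submersion with locally conical fibers.

Choose finitely many $p_j\in I^-(S')$ and $q_j\in I^+(S')$ such that the sets $I^+(p_j)$ cover $S'$, as do the sets $I^-(q_j)$. Put $\Theta=\sum\tau_{p_j}$ and let $0<c<\min_{S'}\Theta$. The level set $S_\infty=\{\Theta=c\}$ is nonempty, since $\Theta$ vanishes at a chronologically minimal $p_j$. It lies in $I^-(S')$, hence in $\bigcup I(p_i,q_j)$, and so it is compact.

Extend $\Theta$ to the family by sections, and intersect $\{\Theta=c\}$ with a compact neighborhood of $S_\infty$. For large $l$ the fibers $S_l$ of this set avoid the boundary of that neighborhood. So they are compact achronal cross-sections, and Theorem 2.9 gives $S_l\cong S_\infty$.

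The projection of $S_l$ to the orbit space of $X_l$ is injective, continuous and open. Its domain is compact and its target is connected and Hausdorff. It is therefore a homeomorphism, also for $l=\infty$. Theorem 6.2 completes the proof. ∎

**Remark 6.5.**

1. For every compact Alexandrov space $\Sigma$ of curvature $\ge1$, the Lorentzian product of $\mathbb R$ with the Euclidean cone over $\Sigma$ is an Alexandrov spacetime. So the list of local models in Theorem 6.1 is exact. The example $\mathbb R\times(\mathbb R^3/\pm1)$ shows that the exceptional curves in Corollary 6.3 occur.
2. Products of $\mathbb R$ with collapsing flat tori show that equality of dimensions is needed in Theorem 6.4.
3. By Theorem 6.2, a finite-dimensional, connected, regular, globally hyperbolic Lorentzian length space with two non-homeomorphic Cauchy sets admits no lower timelike curvature bound. Thus topology change of the kind found in [BGH21] requires unbounded curvature.
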